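\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand\floor[1]{\lfloor #1 \rfloor}
\newcommand\ceil[1]{\lceil #1 \rceil}
\newcommand\la{\lambda}

\begin{document}
\title{Long cycles in graphs with given minimum degree and girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a graph with minimum degree at least $k\ge 3$ and girth at least $g$. The problem of how long a cycle
$G$ must contain goes back to Ore in 1967. We show that $G$ has a cycle of length at least $(1-o(1))M(k,g)$
as $k+g\to\infty$, where $M(k,g)$ is the Moore bound on the number of vertices of $G$. This holds even for $k=3$,
and gives the asymptotic answer to Ore's problem for $g=6$, $8$ and $12$.
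\end{abstract}

Let $k,g\ge 3$ be integers, and let $c(k,g)$ be the largest $c$ such that every (finite, simple) graph with minimum
degree at least $k$ and girth at least $g$ contains a cycle of length at least $c$. Writing $r=\floor{(g-1)/2}$, the
number of vertices of such a graph is at least the \emph{Moore bound}
\[
 M(k,g)=\begin{cases}
 1+k\sum_{i=0}^{r-1}(k-1)^i & \text{if $g$ is odd,}\\[2pt]
 2\sum_{i=0}^{r}(k-1)^i & \text{if $g$ is even.}
 \end{cases}
\]
It is classical that $c(k,3)=k+1=M(k,3)$ and $c(k,4)=2k=M(k,4)$. One may hope that for every $g$, about
as many vertices as the Moore bound provides can be found on a single cycle.

The study of $c(k,g)$ was begun by Ore~\cite{Ore} and continued by many authors; see, for
example,~\cite{EM,EFRS,Voss}. Sudakov and Verstra\"ete~\cite{SV}, in proving a conjecture of Erd\H os on cycle
lengths, showed that $c(k,g)=\Omega(k^r)$ for each fixed $g$. Their constant decays exponentially with $g$. For large
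$g$ one does better by combining a result of Chandran and Subramanian~\cite{CS} on treewidth with one of
Birmel\'e~\cite{Bir}, which gives $c(k,g)=\Omega(M(k,g)/g)$. We know of no earlier bound within an absolute constant
factor of $M(k,g)$. Our main result is such a bound, with the constant tending to~$1$.

\begin{theorem}\label{th1}
For every $\eps>0$ there is a $K$ such that the following holds whenever $k,g\ge 3$ and $k+g\ge K$. Every graph with
minimum degree at least $k$ and girth at least $g$ contains a cycle of length at least $(1-\eps)M(k,g)$.
\end{theorem}

When $g\in\{6,8,12\}$ and $k-1$ is a prime power, incidence graphs of generalized polygons attain the Moore bound
(see~\cite{EJ}). The ratio of consecutive primes tends to $1$, so Theorem~\ref{th1} gives
\[
 c(k,6)\sim 2k^2,\qquad c(k,8)\sim 2k^3,\qquad c(k,12)\sim 2k^5
\]
as $k\to\infty$. At the other extreme, it gives $c(3,g)\ge (2-o(1))2^{g/2}$. To improve the theorem by a constant
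factor in any range of $k$ and $g$, one would have to improve the Moore bound itself by that factor. As far as we
know, only lower-order improvements have been found; see~\cite{EJ,Garbe}.

When $k$ is large, the proof makes little use of the girth, and also yields the following.

\begin{theorem}\label{th2}
Let $G$ have minimum degree at least $k$, where $k\to\infty$, and suppose that the length $c$ of its longest cycle
satisfies $\log c\le k^{o(1)}$. Then $G$ has a subgraph with at most $c$ vertices and average degree at least
$(1-o(1))k$.
\end{theorem}

For comparison, Haslegrave, Hu, Kim, Liu, Luan and Wang~\cite{crux}, assuming only average degree $k$, found a
subgraph with $O(c/\eps)$ vertices and average degree at least $(1-\eps)k$. Theorem~\ref{th2} turns Tur\'an-type
bounds into long cycles with no loss in the constant. For example, with F\"uredi's bound~\cite{Fur}
$\mathrm{ex}(n,K_{3,3})\le (1/2+o(1))n^{5/3}$, it shows that a $K_{3,3}$-free graph of minimum degree $k$ has a cycle
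of length at least $(1-o(1))k^{3/2}$. Brown's graphs~\cite{Brown} show that this is sharp.

The plan is to use depth-first search to locate a small subgraph with weak expansion, and then to find a cycle through
almost all of a nearly regular part of it. Almost spanning cycles in nearly regular weak expanders were found by
Letzter, Methuku and Sudakov~\cite{LMS} and by Christoph, Hunter and Sudakov~\cite{CHS} when the degree is at least
polylogarithmic. Ma and Zhao~\cite{MZ}, adapting an argument of Segal and Verstra\"ete, found them in regular graphs
of large constant degree that satisfy a strengthened toughness condition. Here the degree may be as small as $3$, and
our expanders need not have toughness bounded away from $0$.

Throughout, $|G|$ is the number of vertices of $G$, and $N(S)$ is the set of vertices outside $S$ with a neighbour in
$S$. Logarithms are to base $2$. A \emph{linear forest} is a union of vertex-disjoint paths. Apart from textbook
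results, the proofs of the theorems use two facts. Alon, Hoory and Linial~\cite{AHL} proved that a graph with girth at
least $g$ and \emph{average} degree at least $d\ge 2$ has at least $M(d,g)$ vertices, where $d$ need not be an integer.
Alon~\cite{Alon} proved that the edges of a graph of maximum degree at most $D$ can be partitioned into
$(1/2+o(1))D$ linear forests, as $D\to\infty$.

Our first lemma is essentially that of Birmel\'e~\cite{Bir} and Krivelevich~\cite{Kri}.

\begin{lemma}\label{ldfs}
Let $m\ge 3$ and $T\ge 1$ be integers, and let $G$ be a connected graph with more than $T$ vertices and no cycle longer
than $m$. Then some set $S$ of vertices satisfies $T\le |S|\le 2T$ and $|N(S)|\le m$.
\end{lemma}
\begin{proof}
Take a depth-first search tree of $G$, so that every edge joins a vertex to one of its ancestors (see, e.g.,
\cite[Lemma~2]{Rio}). Let $v$ be furthest from the root among the vertices with at least $T$ proper descendants. The
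subtree rooted at any child of $v$ has at most $T$ vertices, so some union $S$ of these subtrees has $T\le |S|\le 2T$.
Each vertex of $N(S)$ is $v$ or an ancestor of $v$. It is at most $m-2$ steps above $v$, as otherwise it would lie on
a cycle longer than $m$. There is at most one such vertex at each distance from $v$.
\end{proof}

For $0<\phi\le 1$, call a graph $H$ a \emph{$\phi$-expander} if $|N(X)|\ge \phi|X|$ whenever $|X|\le |H|/2$. The next
two lemmas are variants of standard arguments going back to Koml\'os and Szemer\'edi~\cite{KS}. In the first, it is
important that almost every vertex keeps all of its neighbours.

\begin{lemma}\label{lexp}
Let $m$ be a sufficiently large integer, let $\la=\ceil{\log m}$, and let $G$ be a non-empty graph with no cycle
longer than $m$. Then $G$ has a non-empty induced subgraph $H$ such that $|H|\le \la^5m$, $H$ is a
$\la^{-5}$-expander, and all but at most $|H|/\la^2$ vertices of $H$ have the same degree in $H$ as in $G$.
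\end{lemma}
\begin{proof}
Set $T=\la^4m$ and $\psi(x)=\la^{-4}\log(4T/x)$. Call a set $S\subset V(G)$ \emph{tight} if $1\le |S|\le 2T$ and
$|N(S)|\le \psi(|S|)|S|$. A component with at most $T$ vertices is tight, and Lemma~\ref{ldfs} gives a tight set in
any larger component. Let $B$ be a smallest tight set, and let $H=G[B\cup N(B)]$. Put $\alpha=\psi(|B|)$. Since
$\alpha\le \la^{-2}$, we have $|N(B)|\le |B|/\la^2$ and $|H|\le 4T\le \la^5m$. It remains to check the expansion.

Suppose that $X\subset V(H)$ has $|X|\le |H|/2$, and that $W=N_H(X)$ has $|W|<\la^{-5}|X|$. The sets $X$ and
$V(H)\setminus(X\cup W)$ both have size at least $|X|/2>0$, and there is no edge between them. Name them $X_1$ and
$X_2$, in such a way that the numbers $b_i=|X_i\cap B|$ satisfy $b_1\le b_2$, and let $n_i=|X_i\setminus B|$.

Neither $X_i$ contains $B$, since $V(H)=B\cup N(B)$. So neither set $X_i\cap B$ is tight. The neighbourhood of
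$X_i\cap B$ in $G$ lies in $W\cup(X_i\setminus B)$. Since $\psi$ is decreasing and $b_1\le |B|/2$, it follows that
\[
 |W|+n_1\ge (\alpha+\la^{-4})b_1\qquad\text{and}\qquad |W|+n_2\ge \alpha b_2.
\]
On the other hand, $n_1+n_2\le \alpha|B|\le \alpha(b_1+b_2)+|W|$. The second inequality thus gives
$n_1\le \alpha b_1+2|W|$, and then the first gives $b_1\le 3\la^4|W|$. Hence $|X|/2\le b_1+n_1\le 8\la^4|W|$, which is
a contradiction when $\la\ge 16$.
\end{proof}

\begin{lemma}\label{lshort}
Let $H$ be a $\phi$-expander with $n\ge 2$ vertices, and let $U$ be a set of at most $\phi^2n/24$ vertices. Then there
is a set $Z\supset U$ with $|Z|\le 3|U|/\phi$ such that any two vertices of $H-Z$ are joined in $H-Z$ by a path with
at most $7\phi^{-1}\log n$ vertices.
\end{lemma}
\begin{proof}
Let $X$ be a largest subset of $V(H)\setminus U$, possibly empty, with $|X|\le n/2$ and
$|N(X)\setminus U|\le \phi|X|/2$. By expansion $|X|\le 2|U|/\phi$, so $Z=U\cup X$ satisfies
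$|Z|\le 3|U|/\phi\le \phi n/8$. Every set $S\subset V(H)\setminus Z$ with $|S|\le n/2$ has
$|N(S)\setminus Z|\ge \phi|S|/2$. Indeed, for $|S|\le n/4$ this follows from the maximality of $X$, and for $|S|>n/4$
from the bound on $|Z|$. Hence every ball of radius $\ceil{2\phi^{-1}\log n}$ in $H-Z$ has more than $n/2$ vertices,
and any two such balls meet.
\end{proof}

From now on all graphs and parameters depend on an index tending to infinity, which we omit from the notation.
Inequalities are claimed only when this index is large. One parameter is an integer $\la\to\infty$. We say that $H$ is
a \emph{weak expander} if $|H|\le 4^\la$ and $H$ is a $\phi$-expander with $1/\phi\le \la^{O(1)}$. For an integer
$D\ge 3$, a subgraph $\Gamma$ of $H$ is a \emph{$D$-frame} if
\begin{enumerate}
\item[(i)] $|\Gamma|\ge |H|/\la^{O(1)}$,
\item[(ii)] $\Gamma$ has maximum degree at most $D$ and average degree $(1-o(1))D$, and
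\item[(iii)] $\Gamma$ has girth at least $h$, for some integer $h\ge 3$ with $h\log D/\log\la\to\infty$.
\end{enumerate}
Note that $\Gamma$ need not be induced, or even connected.

The next lemma is the heart of the proof. As in~\cite{LMS,CHS,MZ}, we set aside a random part of the graph through
which to make connections. The difficulty is that $D$, and the average length of the given paths, may tend to infinity
arbitrarily slowly, so there are far too many paths to join up using the expansion of $H$. We first use the girth to
merge them by much shorter connections, and use the expansion only when few paths remain. To prepare for this last step
we use the sprinkling argument of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS}, with short paths in place of edges.

\begin{lemma}\label{lmain}
Let $\Gamma$ be a $D$-frame in a weak expander $H$, where $D\to\infty$, and let $q=|\Gamma|$. Let $F$ be a spanning
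linear forest of $\Gamma$ consisting of $o(q)$ paths. Then $H$ has a cycle containing $(1-o(1))q$ edges of $F$.
\end{lemma}
\begin{proof}
Fix $0<\eps<1/20$. We shall find a cycle with at least $(1-13\eps)q$ edges of $F$. Write $n=|H|$, and let $w=\la^C$,
where the positive integer constant $C$ is large enough that $\phi^{-1}\log n=o(w)$.

\smallskip\noindent\emph{Reserving two sets.}
Deleting $o(q)$ edges of $F$, we may assume that each of its paths has at most $\sqrt D$ vertices. Independently for
each path, put all its vertices into a set $R_1$ with probability $\eps$, into a set $R_2$ with probability $\eps$, and
otherwise into neither. Then $|R_i|$ has mean $\eps q$ and variance at most $q\sqrt D=o(q^2)$. All but $o(q)$ vertices
of $\Gamma$ have degree at least $0.9D$. For such a vertex, the number of $\Gamma$-neighbours in $R_i$ has mean at
least $0.9\eps D$ and variance at most $D^{3/2}$. By the inequalities of Chebyshev and Markov, we may fix an outcome in
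which $|R_1|,|R_2|\le 2\eps q$ and every vertex of $\Gamma$ outside a set $E$ of size $o(q)$ has at least $\eps D/2$
$\Gamma$-neighbours in each $R_i$.

For $U\subset V(H)$, let $K_i(U)$ be the union of all subsets of $R_i\setminus U$ that induce a subgraph of $\Gamma$
with minimum degree at least $\eps D/10$. This set can only shrink as $U$ grows. We claim that
\begin{equation}\label{core}
 |R_i\setminus K_i(U)|\le 4\eps^{-1}|E\cup U|.
\end{equation}
To see this, start from $\Gamma[R_i\setminus(E\cup U)]$ and repeatedly delete a vertex of degree less than $\eps D/10$.
Let $S$ be the set of deleted vertices. Then $S$ spans at most $0.1\eps D|S|$ edges of $\Gamma$. Each vertex of $S$ has
at least $0.4\eps D$ neighbours that lie in $E\cup U$ or were deleted before it. So $0.3\eps D|S|\le D|E\cup U|$,
and \eqref{core} follows.

A vertex of $\Gamma-E$ with no $\Gamma$-neighbour in $K_i(U)$ sends at least $\eps D/2$ edges to
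$R_i\setminus K_i(U)$. Hence
\begin{equation}\label{dead}
 \text{at most $9\eps^{-2}|E\cup U|$ vertices of $\Gamma$ have no $\Gamma$-neighbour in $K_i(U)$.}
\end{equation}
In $\Gamma[K_i(U)]$, a ball of radius $j\le \floor{(h-1)/2}$ has at least $(\eps D/10-1)^j\ge 2^j$ vertices. When
$j=\floor{(h-1)/2}$ we have $(\eps D/10-1)^j\ge D^{h/8}$, which by (iii) exceeds any fixed power of $w$. In particular,
since $K_i(\emptyset)$ is non-empty, $q$ exceeds any fixed power of $w$. Also, for $1\le x\le w^{10}$,
\begin{equation}\label{ball}
 \text{every ball of radius $\ceil{\log x}$ in $\Gamma[K_i(U)]$ has at least $x$ vertices.}
\end{equation}

\smallskip\noindent\emph{Making $R_2$ well connected.}
Set $\ell=\floor{q/w^3}$, $u=q/w^4$ and $\gamma=\eps^3/12$. Repeat the following $\ell$ times. Choose two vertices of
$\Gamma$ independently and uniformly at random. If they are joined in $H$ by a path with at most $w$ vertices that is
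disjoint from all paths selected so far, select one such path, and call it a \emph{link}. Let $W$ be the set of all
vertices of links, so $|W|\le q/w^2\le \phi^2n/24$.

By Lemma~\ref{lshort}, whatever has happened before, a trial produces a link provided that both chosen vertices avoid
a certain set of size at most $3q/(\phi w^2)=o(q)$. Thus, for fixed $A,B\subset V(\Gamma)$ of size at least
$\gamma q$, the number of links from $A$ to $B$ stochastically dominates a binomial variable with parameters $\ell$ and
$\gamma^2/4$. Since $u=o(\ell)$, by the Chernoff bound this number exceeds $u$ with probability at least
$1-e^{-\gamma^2\ell/32}$.

Consider only pairs $A$, $B$ which, for some $U\subset V(H)$ with $|U|\le u$, are both unions of components of
$\Gamma[K_2(U)]$. By \eqref{ball} this graph has at most $u$ components, so the number of such pairs is at most
$(n+1)^u4^u=e^{o(\ell)}$. We may therefore fix the links so that each such pair with $|A|,|B|\ge\gamma q$ is joined by
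more than $u$ links.

Let $X,Y\subset R_2$ have size at least $2\gamma q$. No set $U$ of at most $u$ vertices separates $X$ from $Y$ in
$H[R_2\cup W]$. Indeed, let $A$ and $B$ be the unions of the components of $\Gamma[K_2(U)]$ meeting $X$ and $Y$,
respectively. By \eqref{core} both have size at least $\gamma q$, and some link between them avoids $U$. By Menger's
theorem there are more than $u$ disjoint $X$--$Y$ paths in $H[R_2\cup W]$. More than $u/2$ of them avoid any given set
of at most $u/2$ vertices. As $|R_2\cup W|\le q/2$, one of these has at most $w^4$ vertices.

Finally, any $\eps^2q/2$ vertices of $\Gamma$ include at least $\eps^2q/3$ outside $E$, and so have between them at
least $\eps^3q/6=2\gamma q$ neighbours in $R_2$. We have proved the following.
\begin{enumerate}
\item[$(*)$] Suppose that $X,Y\subset V(\Gamma)$ have size at least $\eps^2q/2$, and that $|U|\le u/2$. Then
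$H[(R_2\cup W)\setminus U]$ contains a path with at most $w^4$ vertices whose first vertex has a neighbour in $X$ and
whose last vertex has a neighbour in $Y$.
\end{enumerate}

\noindent\emph{Merging paths through $R_1$.}
The linear forest $F-(R_1\cup R_2\cup W)$ consists of $p_0=o(q)$ paths, with at least $(1-4\eps-o(1))q$ vertices in
total. Starting with these paths and with $U=W$, repeat the following step.

First, while some path has an end-vertex with no $\Gamma$-neighbour in $K_1(U)$, delete that vertex from the path. Let
$p$ be the number of non-empty paths that remain. If $p\le q/w^{10}$, stop. Otherwise, choose for each path a
neighbour in $K_1(U)$ of one of its ends. By \eqref{ball}, the $p$ balls of radius $\ceil{\log(q/p)}$ in
$\Gamma[K_1(U)]$ around the chosen vertices each have size at least $q/p$. Since $|R_1|<q$, two of them meet. Join the
two corresponding paths into one, using at most $2\log(q/p)+3$ vertices of $K_1(U)$, and add these vertices to $U$.

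The paths remain disjoint from each other and from $R_2\cup W$. Since $p$ decreases at every step, at the end we have
\[
 |U|\le |W|+\sum_{p=1}^{p_0}\bigl(2\log(q/p)+3\bigr)\le |W|+2p_0\log(eq/p_0)+3p_0=o(q).
\]
No deleted vertex has a $\Gamma$-neighbour in the final set $K_1(U)$, so by \eqref{dead} only $o(q)$ vertices were
deleted. Moreover, at most $2|U|=o(q)$ edges of the final paths are not in $F$.

Cut the final paths into pieces with exactly $w^9$ vertices, discarding at most $q/w$ vertices in total. We obtain
disjoint paths $P_1,\ldots,P_s$ in $\Gamma-(R_2\cup W)$ with $(1-6\eps)q\le sw^9\le q$.

\smallskip\noindent\emph{Forming the cycle.}
Orient each $P_i$. A \emph{connector} from $i$ to $j$ is a path in $H[R_2\cup W]$ with at most $w^4$ vertices that
starts at a neighbour of one of the last $\ceil{\eps w^9}$ vertices of $P_i$, and ends at a neighbour of one of the
first $\ceil{\eps w^9}$ vertices of $P_j$. We shall choose at most $s$ connectors, and call a connector \emph{free} if
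it is disjoint from those chosen so far. Since $sw^4\le q/w^5\le u/2$, property $(*)$ shows that at all times there is
a free connector from any set of at least $\eps s$ indices to any other such set.

We now follow Ben-Eliezer, Krivelevich and Sudakov~\cite{BKS}, and run a depth-first search on $\{1,\ldots,s\}$.
Initially all indices are new and the stack is empty. Whenever the stack is empty, move a new index onto it. When $i$
is on top of the stack and there is a free connector from $i$ to a new index $j$, choose this connector and move $j$
onto the stack. If there is no such connector, remove $i$ from the stack and call it finished. There is never a free
connector from a finished index to a new one.

Stop when the numbers of finished and new indices are equal. Both are then less than $\eps s$, so the stack holds more
than $(1-2\eps)s$ indices, each joined to the next by a chosen connector. Choose one more free connector, from one of
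the top $\ceil{\eps s}$ indices to one of the bottom $\ceil{\eps s}$. This gives a cycle that runs through at least
$(1-4\eps)s$ of the paths $P_i$, using at least $(1-2\eps)w^9-1$ edges of each. It contains at least
$(1-4\eps)(1-2\eps)(1-6\eps)q-o(q)\ge(1-13\eps)q$ edges of $F$.
\end{proof}

We next remove the assumption that $D\to\infty$, by contracting short paths.

\begin{lemma}\label{lcycle}
If a weak expander $H$ contains a $t$-frame $J$, where $t\ge 3$, then $H$ has a cycle of length at least
$(1-o(1))|J|$.
\end{lemma}
\begin{proof}
Let $N=|J|$. Passing to a subsequence, we may assume that $t\to\infty$ or that $t$ is constant. If $t\to\infty$, then
by Alon's theorem $J$ has a spanning linear forest with $(1-o(1))N$ edges, and Lemma~\ref{lmain} applies. So suppose
that $t$ is constant. Then $J$ has girth at least $h$, where $h/\log\la\to\infty$.

We first show that, for constant $a\ge 2$, a spanning subgraph $J'$ of $J$ with maximum degree at most $a$ and average
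degree $a-o(1)$ has a matching missing only $o(N)$ vertices. Let $A$ be any set of vertices. At most $N/h$ components
of $J'-A$ contain a cycle, and $o(N)$ contain a vertex whose degree in $J'$ is less than $a$. Any other component $X$
sends $a|X|-2(|X|-1)\ge a$ edges to $A$, so there are at most $|A|$ of these. The Tutte--Berge formula now gives the
matching.

Take such a matching in $J$. Delete it, together with one edge at each remaining vertex of degree $t$, and take a
second matching, using $a=t-1$. The union of the two matchings has $(1-o(1))N$ edges and at most $N/h$ cycles.
Deleting an edge from each cycle leaves a spanning linear forest $F$ of $J$ with $f=o(N)$ paths.

Choose an integer $L\to\infty$ so slowly that $Lf=o(N)$, $L\le\la$ and $L^2\le h/\log\la$. Discard fewer than $L$
vertices from the end of each path of $F$, and cut what is left into subpaths with exactly $L$ vertices, which we call
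\emph{beads}. There are $q=(1-o(1))N/L$ beads. Let $H^*$ be the simple graph obtained from $H$ by contracting each bead
to a vertex. Let $\Gamma$ and $F^*$ be the graphs on the set of beads whose edges come from $J$ and from $F$,
respectively. Then $F^*$ is a spanning linear forest of $\Gamma$ with at most $f=o(q)$ paths.

Since $h>2L$, each bead is an induced path of $J$, and at most one edge of $J$ joins any two beads. So $\Gamma$ has
maximum degree at most $D=(t-2)L+2$, and its number of edges is
\[
 tLq/2-(L-1)q-o(N)=(1-o(1))Dq/2.
\]
A cycle of length $j$ in $\Gamma$ gives one of length at most $jL$ in $J$, so $\Gamma$ has girth at least
$h/L\ge L\log\la$. As $q\ge N/(2\la)$, we see that $\Gamma$ is a $D$-frame in $H^*$, with $D\to\infty$.

Suppose that $H$ is a $\phi$-expander. We check that $H^*$ is a $\phi/(2L)$-expander, and hence a weak expander. Let
$X\subset V(H^*)$ have $|X|\le |H^*|/2$. We may assume that $|N(X)|\le |X|/2$, so $Y=V(H^*)\setminus(X\cup N(X))$ has
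size at least $|X|/2$. The smaller of the preimages of $X$ and $Y$ in $H$ has at least $\phi|X|/2$ neighbours, all in
the preimage of $N(X)$. Hence $L|N(X)|\ge\phi|X|/2$, as required.

By Lemma~\ref{lmain}, $H^*$ has a cycle with $(1-o(1))q$ edges of $F^*$. All but $o(q)$ beads are incident with two of
these edges. Lift the cycle to $H$, replacing each edge of $F^*$ by the corresponding edge of $F$, and joining
consecutive edges along the beads. Each of these $(1-o(1))q$ beads is entered at one end and left at the other, so the
lifted cycle has length at least $(1-o(1))qL=(1-o(1))N$.
\end{proof}

It remains to find a large frame. When the girth is large this will be easy. In the remaining cases the degrees in our
expander may be very uneven, and we use the following lemma.

\begin{lemma}\label{lreg}
Let $t\ge 1$ be an integer and let $k\ge 2t\la^3$. Let $H$ be a graph with $1\le n\le 4^\la$ vertices, all but at most
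$n/\la^2$ of which have degree at least $k$. Then $H$ has a subgraph $H'$ with average degree at least
$(1-\la^{-2})k-t\la^3$, and $H'$ has a spanning subgraph $J$ with maximum degree at most $t$ and average degree at
least $(1-4/\la)t$.
\end{lemma}
\begin{proof}
For $1\le j\le 2\la^2$, a \emph{$j$-pair} is a pair $(A,B)$ of disjoint sets of vertices such that $B$ is non-empty,
$|A|\le |B|$, $|A|\le (1-1/\la)^jn$, and every vertex of $B$ has at least $k-\la-jt$ neighbours in $A$. The last
condition forces $A$ to be non-empty. Since $e^{-2\la}n<1$, there is no $2\la^2$-pair.

If there is a $j$-pair for some $j$, choose one with $j$ maximal, shrink $B$ so that $|B|=|A|$, and let $H'$ be the
bipartite graph formed by the edges between $A$ and $B$. Otherwise, let $H'=H$. In both cases $H'$ has the required
average degree. Remove $t$ matchings from $H'$ one after another, each a maximum matching of what is left, and let $J$
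be their union. It is enough to show that each matching misses at most $4|H'|/\la$ vertices. Suppose not, and let $H''$
be the graph from which an offending matching was taken. Each vertex has lost at most $t$ edges in passing from $H'$
to $H''$.

In the first case, the defect form of Hall's theorem gives a set $B'\subset B$ whose neighbourhood $A'$ in $H''$
satisfies $|A'|<|B'|-|A|/\la$. Then $|A'|\le(1-1/\la)|A|$, so $(A',B')$ is a $(j+1)$-pair, a contradiction.

In the second case, the Tutte--Berge formula gives a set $A'$ such that $H''-A'$ has more than $|A'|+4n/\la$
components. In particular, $|A'|\le n/2$. At most $n/\la$ components have more than $\la$ vertices, and at most
$n/\la^2$ contain a vertex whose degree in $H$ is less than $k$. Form $B'$ by taking one vertex from each of the
others. Then $(A',B')$ is a $1$-pair, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
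Suppose that the theorem fails for some $\eps>0$. Then there is a sequence of graphs $G$, with minimum degree at least
$k$ and girth at least $g$, such that $m=M(k,g)\to\infty$ and every cycle of $G$ is shorter than $(1-\eps)m$. Let
$\la=\ceil{\log m}$, and let $H$ be given by Lemma~\ref{lexp}. Then $H$ is a weak expander with $n\le\la^5m$ vertices,
all but at most $n/\la^2$ of which have degree at least $k$. By Lemma~\ref{lcycle}, we obtain a contradiction if we
find a frame in $H$ with at least $(1-o(1))m$ vertices. For a subgraph of this size, condition (i) is automatic.

Note that $(k-1)^r\le m\le 4(k-1)^r$, so $r\le\la$. Also, $M(d,g)$ is a polynomial of degree $r$ in $d-1$ with
non-negative coefficients. If $d=(1-2\la^{-2})k$ then $d-1\ge(1-3\la^{-2})(k-1)$. So, by the theorem of Alon, Hoory and
Linial, every subgraph $H'$ of $G$ with average degree at least $(1-2\la^{-2})k$ satisfies
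\begin{equation}\label{big}
 |H'|\ge (1-3\la^{-2})^r m=(1-o(1))m.
\end{equation}
Passing to a subsequence, we may assume that one of the following two cases always holds.

Suppose first that $\log k>\sqrt\la$. Apply Lemma~\ref{lreg} to $H$ with $t=\floor{\sqrt k}$. Since
$t\la^3\le k/\la^2$, \eqref{big} shows that the resulting graphs satisfy $|J|=|H'|\ge(1-o(1))m$. Since
$\log t/\log\la\to\infty$, the graph $J$ is a $t$-frame, as required.

Suppose instead that $\log k\le\sqrt\la$. Since $r\log k\ge\la-3$, we have $r\ge\sqrt\la/2$. The average degree $d$ of
$H$ is at least $(1-\la^{-2})k$, so $n\ge(1-o(1))m$ by \eqref{big}. But $d$ cannot be much larger than $k$: the
theorem of Alon, Hoory and Linial gives
\[
 (d-1)^r\le n\le\la^5m\le 4\la^5(k-1)^r,
\]
and $(4\la^5)^{1/r}\to 1$. Thus $d=(1+o(1))k$, and
\[
 \sum_{v\in V(H)}\max\{d_H(v)-k,0\}=(d-k)n+\sum_{v\in V(H)}\max\{k-d_H(v),0\}=o(kn).
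\]
We may therefore delete $o(kn)$ edges from $H$ to obtain a spanning subgraph $J$ with maximum degree at most $k$ and
average degree $(1-o(1))k$. Since $g\log k\ge\la-3$, this subgraph is a $k$-frame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Apply Lemma~\ref{lexp} with $m=c\ge k+1$, so that $\la\to\infty$ and $\la\le k^{o(1)}$. Then apply Lemma~\ref{lreg}
with $t=\floor{\sqrt k}$. The graph $H'$ obtained has average degree at least $(1-o(1))k$, so we are done if
$|H'|\le c$. Otherwise $|J|=|H'|>c\ge |H|/\la^5$. Since $\log t/\log\la\to\infty$, the graph $J$ is a $t$-frame, with
$h=3$. By Lemma~\ref{lcycle} we have $c\ge(1-o(1))|H'|$. A random set of $c$ vertices of $H'$ induces a subgraph whose
expected average degree is $(c-1)/(|H'|-1)=1-o(1)$ times that of $H'$, and the result follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} M.~Ajtai, J.~Koml\'os and E.~Szemer\'edi,
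 Largest random component of a $k$-cube,
 \emph{Combinatorica} {\bf 2} (1982), 1--7.

\bibitem{Alon} N.~Alon,
 The linear arboricity of graphs,
 \emph{Israel J. Math.} {\bf 62} (1988), 311--325.

\bibitem{AHL} N.~Alon, S.~Hoory and N.~Linial,
 The Moore bound for irregular graphs,
 \emph{Graphs Combin.} {\bf 18} (2002), 53--57.

\bibitem{BKS} I.~Ben-Eliezer, M.~Krivelevich and B.~Sudakov,
 The size Ramsey number of a directed path,
 \emph{J. Combin. Theory Ser. B} {\bf 102} (2012), 743--755.

\bibitem{Bir} E.~Birmel\'e,
 Tree-width and circumference of graphs,
 \emph{J. Graph Theory} {\bf 43} (2003), 24--25.

\bibitem{Brown} W.G.~Brown,
 On graphs that do not contain a Thomsen graph,
 \emph{Canad. Math. Bull.} {\bf 9} (1966), 281--285.

\bibitem{CS} L.S.~Chandran and C.R.~Subramanian,
 Girth and treewidth,
 \emph{J. Combin. Theory Ser. B} {\bf 93} (2005), 23--32.

\bibitem{CHS} M.~Christoph, Z.~Hunter and B.~Sudakov,
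 Thinning and sprinkling: from robust sampling to almost Hamiltonicity,
 arXiv:2609.30165.

\bibitem{EM} M.N.~Ellingham and D.K.~Menser,
 Girth, minimum degree, and circumference,
 \emph{J. Graph Theory} {\bf 34} (2000), 221--233.

\bibitem{EFRS} P.~Erd\H os, R.J.~Faudree, C.C.~Rousseau and R.H.~Schelp,
 The number of cycle lengths in graphs of given minimum degree and girth,
 \emph{Discrete Math.} {\bf 200} (1999), 55--60.

\bibitem{EJ} G.~Exoo and R.~Jajcay,
 Dynamic cage survey,
 \emph{Electron. J. Combin.}, Dynamic Survey DS16 (2013).

\bibitem{Fur} Z.~F\"uredi,
 An upper bound on Zarankiewicz' problem,
 \emph{Combin. Probab. Comput.} {\bf 5} (1996), 29--33.

\bibitem{Garbe} F.~Garbe,
 An improved Moore bound for girths seven and eleven,
 arXiv:2611.26037.

\bibitem{crux} J.~Haslegrave, J.~Hu, J.~Kim, H.~Liu, B.~Luan and G.~Wang,
 Crux and long cycles in graphs,
 \emph{SIAM J. Discrete Math.} {\bf 36} (2022), 2942--2958.

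\bibitem{KS} J.~Koml\'os and E.~Szemer\'edi,
 Topological cliques in graphs II,
 \emph{Combin. Probab. Comput.} {\bf 5} (1996), 79--90.

\bibitem{Kri} M.~Krivelevich,
 Long cycles in locally expanding graphs, with applications,
 \emph{Combinatorica} {\bf 39} (2019), 135--151.

\bibitem{LMS} S.~Letzter, A.~Methuku and B.~Sudakov,
 Nearly Hamilton cycles in sublinear expanders, and applications,
 arXiv:2503.07147.

\bibitem{MZ} J.~Ma and Z.~Zhao,
 Linear circumference in vertex-transitive graphs,
 arXiv:2610.02053.

\bibitem{Ore} O.~Ore,
 On a graph theorem by Dirac,
 \emph{J. Combin. Theory} {\bf 2} (1967), 383--392.

\bibitem{Rio} O.~Riordan,
 Long cycles in random subgraphs of graphs with large minimum degree,
 \emph{Random Structures Algorithms} {\bf 45} (2014), 764--767.

\bibitem{SV} B.~Sudakov and J.~Verstra\"ete,
 Cycle lengths in sparse graphs,
 \emph{Combinatorica} {\bf 28} (2008), 357--372.

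\bibitem{Voss} H.-J.~Voss,
 \emph{Cycles and Bridges in Graphs},
 Kluwer, Dordrecht, 1991.

\end{thebibliography}
\end{document}
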